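\documentclass[11pt]{article}

\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{property}[theorem]{Property}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Deterministic Incremental Topological Ordering with Polylogarithmic Recourse per Node}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Edges are inserted one at a time into a directed acyclic graph on $n$ nodes, and a topological ordering must be available after each insertion. We ask how often the nodes have to be moved. The algorithm of Bhattacharya and Kulkarni~\cite{BK} makes $\tilde O(nm^{1/3})$ moves in expectation over $m$ insertions, and every \emph{local} algorithm needs $\Omega(n\sqrt m)$ moves~\cite{HKMST}.

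We give a deterministic polynomial-time algorithm in which \emph{every node} moves only $\mathrm{polylog}(n)$ times, however many edges are inserted. This is optimal up to the exponent of the logarithm. The ordering is given explicitly by integer priorities of magnitude $O(n)$, so the result extends the polylogarithmic bounds for list labeling from total orders to arbitrary acyclic graphs. It also yields an ordering of the strongly connected components, and a satisfying assignment of a growing 2-CNF formula, with polylogarithmically many changes per node or variable.

The algorithm learns a metric on the nodes together with the ordering, by means of Bregman projections. We show that a projection changes the labels by a sparse vector plus a slowly varying one, and that the second part can be discarded at almost no cost.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph on $n$ nodes that starts with no edges and receives $m$ edges, one at a time. We must report the first insertion that closes a cycle. Until then we must maintain a \emph{priority} $\pi(v)$ for each node, such that $\pi(u)<\pi(v)$ for every edge $(u,v)$. Sorting by priority, with ties broken by name, gives a topological ordering. A node \emph{moves} when its priority changes, and its \emph{recourse} is the number of times this happens during the whole sequence. Recomputing the ordering after every insertion only guarantees recourse $m$ per node. We prove that a polylogarithmic number of moves is enough.

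\begin{theorem}\label{th:main}
There is a deterministic polynomial-time algorithm for incremental cycle detection and topological ordering that maintains integer priorities of absolute value $O(n)$, and that changes the priority of each node $O(\log^{12}n)$ times over the entire sequence of insertions.
\end{theorem}

\subsection{Perspective}

An algorithm that keeps an explicit ordering has two costs: deciding which nodes to move, and moving them. The classical lower bounds for the problem count the moves. Ramalingam and Reps~\cite{RR} showed that $\Omega(n\log n)$ moves can be necessary. Haeupler et al.~\cite{HKMST} proved a bound of $\Omega(n\sqrt m)$ for local algorithms, which move only nodes lying between the endpoints of the new edge. A polynomial lower bound of this kind for all algorithms would rule out near-linear update time for explicit orderings. Three algorithmic results describe what was known.\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.}

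\smallskip\noindent{\bf Result (1):} An ordering can be maintained deterministically in total time $O(m\cdot\min(m^{1/2},n^{2/3}))$, and also in total time $O(n^2\log n)$~\cite{HKMST,BFGT}.

\smallskip\noindent{\bf Result (2):} Bhattacharya and Kulkarni~\cite{BK}, building on Bernstein and Chechik~\cite{BC}, maintain an ordering in $\tilde O(m^{4/3})$ expected total time. Their analysis bounds the expected number of moves by $\tilde O(nm^{1/3})$. The edges have to be chosen independently of the algorithm's random bits.

\smallskip\noindent{\bf Result (3):} Chen et al.~\cite{CKLMP} detect the first cycle, and maintain the strongly connected components, deterministically in $m^{1+o(1)}$ total time; see also~\cite{KMPS}. They use an interior point method, and leave the maintenance of an ordering open.

\medskip\noindent{\bf Significance of Theorem~\ref{th:main}.}
The theorem settles the recourse of the problem up to polylogarithmic factors. To our knowledge, the best previously published bound on the total number of moves was that of result (2), which lies between $n^{4/3}$ and $n^{5/3}$. Ours is $\tilde O(n)$ at every density. It is deterministic, so it holds against an adversary who inspects the ordering before choosing each edge. It also holds for each node separately. Thus, for any assignment of costs to the nodes, the total cost of the moves is within a polylogarithmic factor of the cost of moving every node once. In particular, rescanning all edges of a node whenever it moves takes $\tilde O(m)$ steps in total.

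Suppose that the non-isolated nodes always form a chain, and each new node is linked to its predecessor and successor. Then our problem is \emph{list labeling} with $O(n)$ labels. Polylogarithmic bounds are known for this special case, both amortized~\cite{IKR} and per item~\cite{DFGK}, and deterministic algorithms need $\Omega(n\log^2n)$ relabelings~\cite{BKS}. Theorem~\ref{th:main} shows that arbitrary partial orders cost only a polylogarithmic factor more. It has two further consequences, proved in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor:main}
Deterministic polynomial-time algorithms can maintain the following.
\begin{enumerate}
\item A topological ordering of the strongly connected components of an incremental graph, in which each node moves $O(\log^{13}n)$ times.
\item A satisfying assignment of a 2-CNF formula on $n$ variables under clause insertions, for as long as one exists, in which each variable is flipped $O(\log^{13}n)$ times.
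\end{enumerate}
\end{corollary}

These are bounds on recourse, and we do not improve the update times in results (1)--(3). Our algorithm solves $\tilde O(n)$ convex programs with $O(n^2)$ variables each. We leave open whether the same guarantee can be achieved in near-linear total time.

\medskip\noindent{\bf Our Technique.}
The valid labelings of $G$ form a convex set that shrinks with each insertion. So we are chasing nested convex bodies~\cite{BBEKU}, except that movement is measured in Hamming distance. A standard way to chase convex bodies is to project onto each new body with respect to a Bregman divergence~\cite{Bregman}; see~\cite{BBLS} for applications to recourse. The divergences of successive projections add up to at most the divergence to a final solution. The difficulty is that a projection may change \emph{every} label by a small amount.

We therefore project a larger object, consisting of labels $x$ and a metric $d$ on the nodes. The labels must be roughly $1$-Lipschitz with respect to $d$, and must increase by roughly $d(u,v)$ along each edge $(u,v)$. At each distance scale, every node spreads a constant amount of weight over the nodes near it. The weights are normalized as in matrix scaling~\cite{Sinkhorn}, and are slightly tilted according to the labels. Our divergence is the relative entropy of these weights. It starts at $\tilde O(n)$ and has two properties.

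First, a projection of divergence $\Delta$ changes the labels by a function that has a very small Lipschitz constant outside a set of $\tilde O(\Delta)$ nodes. This is in the spirit of Lipschitz truncation in analysis~\cite{AF}. We relabel only the exceptional nodes and discard the rest of the change. Second, discarding it raises the divergence of any \emph{future} projection by a factor of only $1+1/\log n$, provided that we loosen the constraints by $O(1/\log n)$.

Both losses can be afforded $O(\log n)$ times in succession. We accordingly arrange the projections in a binary recursion whose constraints become looser with depth, like the density thresholds in~\cite{IKR}. This gives $\tilde O(n)$ moves in total. To bound the moves of each node, we represent a node by several copies, and double their number whenever it has moved too often. This last step resembles Clarkson's reweighting~\cite{Clarkson}.

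\section{Our Algorithm: Proof of Theorem~\ref{th:main}}

Most of this section proves the following bound on the total recourse.

\begin{theorem}\label{th:total}
A deterministic polynomial-time algorithm detects the first cycle, and until then maintains rational labels $x(v)$ such that $x(v)-x(u)\ge 1/4$ for every edge $(u,v)$, and any two labels differ by at most $2n$. It makes $O(n\log^{11}n)$ label changes in total.
\end{theorem}

Section~\ref{sec:prelim} defines the divergence, and Section~\ref{sec:two} proves its two properties. Section~\ref{sec:algo} describes the algorithm, and Section~\ref{sec:total} completes the proof of Theorem~\ref{th:total}. Section~\ref{sec:node} derives Theorem~\ref{th:main}.

\subsection{Preliminaries}\label{sec:prelim}

We assume that $n$ exceeds a sufficiently large absolute constant; for smaller $n$ we can recompute the ordering from scratch whenever it becomes invalid. Let $L=\lceil\log_2n\rceil$, so that $e^{-L}\le 1/n$. The set of \emph{scales} is $R=\{1,2,4,\dots,2^L\}$. A function $g$ is \emph{$\beta$-Lipschitz} with respect to a metric $d$ if $|g(u)-g(v)|\le\beta\, d(u,v)$ for all $u,v$ in its domain.

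\begin{fact}[\cite{McShane}]\label{fact:ext}
A $\beta$-Lipschitz function $g$ on $U\subseteq V$ extends to a $\beta$-Lipschitz function on $V$. One extension is $v\mapsto\min_{w\in U}\,(g(w)+\beta\, d(v,w))$, or the zero function if $U=\emptyset$.
\end{fact}

\begin{definition}
A \emph{state} is a triple $z=(x,d,b)$. Here $d$ is a metric on $V$ with $1\le d(u,v)\le n$ for $u\ne v$, the labeling $x:V\to\R$ is $2$-Lipschitz with respect to $d$, and $b:R\times V\to\R$ is arbitrary.

For $\alpha\in[0,1/2]$, let $K(G,\alpha)$ be the set of states in which $x$ is $(1+\alpha)$-Lipschitz and
\[
x(v)-x(u)\ \ge\ (1-\alpha)\,d(u,v)\qquad\text{for every edge $(u,v)$ of $G$.}
\]
\end{definition}

The set $K(G,\alpha)$ is a polyhedron. It shrinks when edges are inserted and grows with $\alpha$. It is nonempty when $G$ is acyclic: let $x(v)$ be the rank of $v$ in a topological ordering, and let $d(u,v)=|x(u)-x(v)|$.

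A state $z$ gives each \emph{triple} $(r,u,v)\in R\times V\times V$, including those with $u=v$, the \emph{weight}
\begin{equation}\label{eq:weight}
P_z(r,u,v)=\exp\left(-b(r,u)-b(r,v)-\frac{d(u,v)}{r}-\frac{x(v)-x(u)}{Lr}\right).
\end{equation}
The \emph{load} of a node $v$ at scale $r$ is
\[
\lambda_z(r,v)=\sum_{w\in V}\big(P_z(r,v,w)+P_z(r,w,v)\big).
\]
A state is \emph{balanced} if all its loads lie in $[1,4]$.

\begin{lemma}\label{lm:bounds}
Let $b$ be the third component of a balanced state. Then $1/(3n)\le e^{-b(r,v)}\le\sqrt2$ for all $r,v$. Moreover, every state $z=(x,d,b)$ with this third component satisfies
\begin{equation}\label{eq:bounds}
\frac{1}{9n^2}\,e^{-2d(u,v)/r}\ \le\ P_z(r,u,v)\ \le\ 2\,e^{-d(u,v)/(2r)}.
\end{equation}
In particular, a triple with $d(u,v)>10Lr$ has weight at most $2n^{-5}$.
\end{lemma}

\begin{proof}
In every state, $|x(v)-x(u)|/L\le d(u,v)/2$. In the balanced state, the term $w=v$ of the load gives $2e^{-2b(r,v)}\le4$. Each of the $2n$ weights in the load is then at most $\sqrt2\,e^{-b(r,v)}$. Since the load is at least $1$, we get $e^{-b(r,v)}\ge1/(3n)$. Substituting these bounds into~\eqref{eq:weight} gives~\eqref{eq:bounds}.
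\end{proof}

For $p,q>0$ let $\varphi(p,q)=q-p+p\ln(p/q)$. The inequality $\ln\sqrt{p/q}\ge1-\sqrt{q/p}$ gives
\begin{equation}\label{eq:hellinger}
\varphi(p,q)\ \ge\ q\,\big(\sqrt{p/q}-1\big)^2 .
\end{equation}

\begin{definition}
The \emph{divergence} from a state $z$ to a state $y$, and the \emph{share} of a node $v$ in it, are
\begin{align*}
D(z,y)&=\sum_{r,u,w}\varphi\big(P_z(r,u,w),P_y(r,u,w)\big),\\
D_v(z,y)&=\sum_{r,w}\Big[\varphi\big(P_z(r,v,w),P_y(r,v,w)\big)+\varphi\big(P_z(r,w,v),P_y(r,w,v)\big)\Big].
\end{align*}
For acyclic $G$, let $\Delta(z,G,\alpha)=\min_{y\in K(G,\alpha)}D(z,y)$. A minimizer is a \emph{projection} of $z$ onto $K(G,\alpha)$.
\end{definition}

The shares are nonnegative and add up to $2D(z,y)$. To see that the minimum is attained, note that adding a constant to all labels does not change the weights. After fixing one label, the pair $(x,d)$ ranges over a compact set, and the term of the triple $(r,v,v)$ tends to infinity with $|b(r,v)|$.

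\begin{lemma}\label{lm:proj}
Let $z^\circ$ be a projection of $z$ onto $K(G,\alpha)$. Then $z^\circ$ has the same loads as $z$. Furthermore, for every acyclic $G'\supseteq G$,
\[
\Delta(z,G',\alpha)\ \ge\ \Delta(z,G,\alpha)+\Delta(z^\circ,G',\alpha).
\]
\end{lemma}

\begin{proof}
Let $\Phi(y)$ be the sum of all weights of $y$. The logarithm of each weight is a linear function of the state. Hence $\Phi$ is convex, and
\[
D(z,y)=\Phi(y)-\Phi(z)-\langle\nabla\Phi(z),y-z\rangle .
\]
The derivative of $D(z,y)$ in the coordinate $b(r,v)$ of $y$ is $\lambda_z(r,v)-\lambda_y(r,v)$. This coordinate is unconstrained, so the derivative vanishes at $y=z^\circ$.

Next, for every $y\in K(G',\alpha)\subseteq K(G,\alpha)$, the optimality of $z^\circ$ gives
\[
D(z,y)-D(z,z^\circ)-D(z^\circ,y)=\langle\nabla\Phi(z^\circ)-\nabla\Phi(z),\,y-z^\circ\rangle\ \ge\ 0 .
\]
Taking $y$ to be a projection of $z$ onto $K(G',\alpha)$ proves the second claim.
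\end{proof}

The algorithm uses approximate projections. The next lemma follows from Lemma~\ref{lm:proj} and the ellipsoid method, and is proved in Appendix~\ref{app:precision}.

\begin{lemma}\label{lm:approx}
Let $z$ be a rational state with all loads in $[5/4,11/4]$, let $G$ be acyclic, and let $\alpha\in[0,1/2]$ be a multiple of $1/(4L)$. There is a deterministic polynomial-time procedure {\rm PROJECT}$(z,G,\alpha)$ that returns a balanced state $z'\in K(G,\alpha)$, of $n^{O(1)}$ bits, with the following properties.
\begin{itemize}
\item[\rm(P1)] Each load of $z'$ is within $1/n$ of the corresponding load of $z$.
\item[\rm(P2)] $D(z,z')\le\Delta(z,G,\alpha)+1/n$.
\item[\rm(P3)] $\Delta(z,G',\alpha)\ge\Delta(z,G,\alpha)+\Delta(z',G',\alpha)-1/n$ for every acyclic $G'\supseteq G$.
\end{itemize}
\end{lemma}

\subsection{Two properties of the divergence}\label{sec:two}

The first lemma concerns two nodes with small shares. Their labels change by nearly the same amount, and their distance does not shrink by much.

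\begin{lemma}[Rigidity]\label{lm:rigid}
There are absolute constants $C\ge1$ and $\rho_0>0$ with the following property. Let $z=(x,d,b)$ and $z'=(x',d',b')$ be balanced states, let $h=x'-x$, and let $0<\rho\le\rho_0$. If $D_u(z,z')\le\rho$ and $D_v(z,z')\le\rho$, then
\[
\text{\rm(a)}\quad|h(u)-h(v)|\le CL\sqrt\rho\;d'(u,v),\qquad\qquad
\text{\rm(b)}\quad d(u,v)\le CL\,d'(u,v).
\]
\end{lemma}

\begin{proof}
Assume $u\ne v$, and choose the scale $r$ with $d'(u,v)\le r<2d'(u,v)$. Write $P(\cdot,\cdot)$ and $P'(\cdot,\cdot)$ for the weights of $z$ and $z'$ at this scale. We look for a node $w$ whose weights with both $u$ and $v$ have hardly changed.

Let $N=\{w:d'(u,w)\le10Lr\}$. We claim that for $w\in N$ the four numbers
\begin{equation}\label{eq:four}
P'(u,w),\quad P'(w,u),\quad P'(v,w),\quad P'(w,v)
\end{equation}
are within an absolute constant factor of each other. For every $w\in V$ we have $|d'(u,w)-d'(v,w)|\le r$, and also $|x'(u)-x'(v)|/L\le r$. So both $P'(v,w)/P'(u,w)$ and $P'(w,v)/P'(w,u)$ are within a factor $e^2$ of $\kappa=e^{b'(r,u)-b'(r,v)}$. Summing over $w$, the ratio of the loads of $v$ and $u$ is within a factor $e^2$ of $\kappa$ as well. As $z'$ is balanced, $\kappa=\Theta(1)$. Finally, for $w\in N$,
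\[
\left|\ln\frac{P'(u,w)}{P'(w,u)}\right|=\frac{2\,|x'(w)-x'(u)|}{Lr}\le40 .
\]
This proves the claim.

By Lemma~\ref{lm:bounds}, the nodes outside $N$ contribute at most $4n^{-4}$ to the load $\lambda_{z'}(r,u)\ge1$. Together with the claim, this gives $\sum_{w\in N}P'(u,w)=\Omega(1)$. Let $t_1(w),\dots,t_4(w)$ be the values of $P/P'$ on the four pairs in~\eqref{eq:four}, in that order. By~\eqref{eq:hellinger} and the claim,
\[
\sum_{w\in N}P'(u,w)\sum_{i=1}^4\big(\sqrt{t_i(w)}-1\big)^2=O\big(D_u(z,z')+D_v(z,z')\big)=O(\rho).
\]
Hence there is a node $w\in N$ whose inner sum is $O(\rho)$. If $\rho_0$ is small enough, then $t_i(w)\ge1/2$ and $|\ln t_i(w)|=O(\sqrt\rho)$ for all four $i$.

The terms of~\eqref{eq:weight} that involve $b$ and $d$ are symmetric in the two nodes. Therefore
\[
\ln t_1(w)-\ln t_2(w)=\frac{2(h(w)-h(u))}{Lr},\qquad
\ln t_3(w)-\ln t_4(w)=\frac{2(h(w)-h(v))}{Lr}.
\]
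Subtracting gives $|h(u)-h(v)|=O(Lr\sqrt\rho)$, which is (a).

Both $d'(u,w)$ and $d'(v,w)$ are at most $(10L+1)r$. By the lower bound in~\eqref{eq:bounds}, $P'(u,w)$ and $P'(v,w)$ are at least $e^{-O(L)}$. Since $t_i(w)\ge1/2$, so are $P(u,w)$ and $P(v,w)$. The upper bound in~\eqref{eq:bounds} now shows that $d(u,w)$ and $d(v,w)$ are $O(Lr)$. The triangle inequality gives (b).
\end{proof}

The second lemma says that adding a slowly varying function to the labels has little effect on projections, if the constraints are loosened slightly. The graph $G$ in its statement is arbitrary, so it may contain edges that have not yet arrived.

\begin{lemma}[Perturbation]\label{lm:perturb}
There is an absolute rational constant $c\in(0,1]$ such that the following holds with $\delta=c/L^3$. Let $z=(x,d,b)$ be a balanced state in which $x$ is $(3/2)$-Lipschitz. Let $g:V\to\R$ be $\delta$-Lipschitz with respect to $d$, and let $\hat z=(x+g,d,b)$.
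\begin{itemize}
\item[\rm(a)] Each load of $\hat z$ is within $1/(8L)$ of the corresponding load of $z$.
\item[\rm(b)] For every acyclic graph $G$ and every $\alpha\in[0,\frac12-\frac1{4L}]$,
\[
\Delta\Big(\hat z,G,\alpha+\frac1{4L}\Big)\ \le\ \Big(1+\frac1L\Big)\Delta(z,G,\alpha)+\frac1n .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The constants in the $O(\cdot)$ notation below do not depend on $c$. Note that $\hat z$ is a state, and that~\eqref{eq:bounds} applies to it. A triple with $d(u,v)\le10Lr$ changes its weight by a factor $1\pm O(\delta)$. Every other triple has weight at most $2n^{-5}$ in both states. This proves (a).

For (b), let $y=(x',d',b')$ be a projection of $z$ onto $K(G,\alpha)$, and let $\Delta=D(z,y)$. The state $y$ is balanced by Lemma~\ref{lm:proj}. We would like to add $g$ to its labels too, but $g$ need not vary slowly with respect to $d'$. So we first repair $g$ on a few nodes. Let
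\[
Y=\{v:D_v(z,y)>\rho_0\},\qquad\text{so that}\qquad|Y|\le2\Delta/\rho_0 .
\]
By Lemma~\ref{lm:rigid}(b), the restriction of $g$ to $V\setminus Y$ is $(CL\delta)$-Lipschitz with respect to $d'$. Extend it by Fact~\ref{fact:ext} to a $(CL\delta)$-Lipschitz function $g'$ on $V$. Since $CL\delta\le1/(4L)$, the state $\hat y=(x'+g',d',b')$ lies in $K(G,\alpha+\frac1{4L})$. It remains to bound $D(\hat z,\hat y)$.

Fix a triple $(r,u,v)$. Let $p,\hat p,q,\hat q$ be its weights in $z,\hat z,y,\hat y$, all of which obey~\eqref{eq:bounds}. Put $a=d(u,v)/r$ and $a'=d'(u,v)/r$. Then $\hat p=pe^{-s}$ and $\hat q=qe^{-s'}$, where
\[
s=\frac{g(v)-g(u)}{Lr},\qquad s'=\frac{g'(v)-g'(u)}{Lr},\qquad|s|\le\frac{\delta a}{L},\qquad|s'|\le C\delta a'.
\]
Let $\xi=s-s'$, and observe that $\xi=0$ if $u,v\notin Y$. With $t=\ln(q/p)$ and $f(t)=e^t-1-t$, we have
\[
\varphi(p,q)=p\,f(t),\qquad\varphi(\hat p,\hat q)=e^{-s}p\,f(t+\xi).
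\]
We will use that $|t|\le f(t)+1$ for all real $t$. Every triple falls into at least one of four cases.

\smallskip\noindent{\bf Case 1: $a\le100L$ and $a'\le100L$.}
Here $|s|=O(\delta)$ and $|\xi|=O(L\delta)$. We have
\[
f(t+\xi)=e^\xi f(t)+(e^\xi-1)\,t+f(\xi)\ \le\ \big(1+O(|\xi|)\big)f(t)+O(|\xi|).
\]
Thus $\varphi(\hat p,\hat q)\le(1+O(L\delta))\,\varphi(p,q)+O(L\delta)\,p$, and the last term is absent if $u,v\notin Y$.

\smallskip\noindent{\bf Case 2: $a\le10L$ and $a'>100L$.}
By~\eqref{eq:bounds}, $p\ge e^{-23L}$ and $q\le2e^{-a'/2}$. Hence $t\le-a'/4$ and $f(t)\ge a'/5$. Since $|\xi|=O(\delta a')$, we also have $t+\xi\le0$. The function $f$ is $1$-Lipschitz on $(-\infty,0]$, so $f(t+\xi)\le(1+O(\delta))f(t)$. As $|s|=O(\delta)$, we obtain $\varphi(\hat p,\hat q)\le(1+O(\delta))\,\varphi(p,q)$.

\smallskip\noindent{\bf Case 3: $a>100L$ and $a'\le10L$.}
By~\eqref{eq:bounds}, $p,\hat p\le2e^{-50L}$ and $q,\hat q\ge e^{-23L}$. Since $\hat p\le\hat q$, we have $\varphi(\hat p,\hat q)\le\hat q\le(1+O(L\delta))\,q$. By~\eqref{eq:hellinger}, $\varphi(p,q)\ge(1-1/n)\,q$. Thus $\varphi(\hat p,\hat q)\le(1+O(L\delta+1/n))\,\varphi(p,q)$.

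\smallskip\noindent{\bf Case 4: $a>10L$ and $a'>10L$.}
Here $\hat p,\hat q\le2n^{-5}$. Since $a'\le n$, we also have $\ln(\hat p/\hat q)\le O(n)$ by~\eqref{eq:bounds}. So $\varphi(\hat p,\hat q)=O(n^{-4})$, and all such triples together contribute at most $1/n$.

\smallskip
Because $z$ is balanced, the triples that contain a node of $Y$ have total weight at most $4(L+1)|Y|=O(L\Delta)$ in $z$. Summing over all triples, we get
\[
D(\hat z,\hat y)\ \le\ \big(1+O(L^2\delta+1/n)\big)\Delta+1/n .
\]
Since $L^2\delta=c/L$, this proves (b) when $c$ is small enough.
\end{proof}

\subsection{The algorithm}\label{sec:algo}

\noindent{\bf The initial state.}
The state $z_0$ has all labels equal to $0$, and $d(u,v)=n$ for all $u\ne v$. We take $b(r,v)=b_r$ independent of $v$. Every load at scale $r$ then equals $2e^{-2b_r}(1+(n-1)e^{-n/r})$, and we choose a rational $b_r$ that brings this within $1/(4L)$ of $2$.

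\begin{lemma}\label{lm:initial}
There is an absolute constant $C_0$ such that $\Delta(z_0,G,0)\le C_0\,nL^2$ for every acyclic $G$.
\end{lemma}

\begin{proof}
Let $x^*$ be the rank function of a topological ordering, let $d^*(u,v)=|x^*(u)-x^*(v)|$, and let $b^*\equiv L$. The state $y=(x^*,d^*,b^*)$ lies in $K(G,0)$. Consider a triple $(r,u,v)$ with weights $p$ in $z_0$ and $q$ in $y$, and let $a=d(u,v)/r$. Then $q\le n^{-2}$. Since $d^*\le d$ and $e^{-2b_r}\le2$, we also have $\ln(p/q)\le2L+1+a/L$. So $\varphi(p,q)\le n^{-2}+O(L)\,p$ if $a\le10L$. Otherwise $p\le2n^{-5}$, and $\varphi(p,q)=O(n^{-2})$. The lemma follows because the total weight of $z_0$ is $O(nL)$.
\end{proof}

\noindent{\bf Parameters.}
Take $C$ (which we may assume is an integer) from Lemma~\ref{lm:rigid} and $\delta$ from Lemma~\ref{lm:perturb}. Set
\[
\rho=\Big(\frac{\delta}{CL}\Big)^2=\Theta(L^{-8}),\qquad T_k=\frac\rho2\Big(2-\frac2L\Big)^k .
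\]
Then $\rho\le\rho_0$ and $CL\sqrt\rho=\delta$. Let $H$ be the least integer with $T_H>C_0nL^2$. For $k\le2L$ we have $(1-1/L)^k\ge1/16$. It follows that
\begin{equation}\label{eq:H}
H\le2L\qquad\text{and}\qquad2^H=O(nL^2/\rho)=O(nL^{10}).
\end{equation}
The \emph{tolerance} at level $k\in\{0,\dots,H\}$ is $\alpha_k=(H-k)/(4L)$, which lies in $[0,1/2]$.

\medskip\noindent{\bf Handling the insertions.}
The algorithm is a single call RUN$(H,z_0)$ of a recursive subroutine, made before the first insertion. The graph $G$ and the array of current labels are global variables. When RUN$(k,z)$ is called with $z=(x,d,b)$, the array holds $x$, and it holds $x$ again when the call returns.

Only the calls at level $0$ read insertions. Such a call leaves the labels alone for as long as each new edge $(u,v)$ satisfies $x(v)-x(u)\ge1/4$. At the first edge that does not, it tests $G$ for a cycle. If there is one, the algorithm reports it and stops. Otherwise the call returns.

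A call at level $k\ge1$ has four phases; see Figure~\ref{fig:run}.
\begin{enumerate}
\item In phase I, it calls RUN$(k-1,z)$.
\item In phase II, it computes $z'=(x',d',b')=\text{PROJECT}(z,G,\alpha_k)$ for the current graph $G$. By evaluating the shares to within $\rho/4$, it finds a set $X$ with
\begin{equation}\label{eq:X}
\{v:D_v(z,z')>\rho\}\ \subseteq\ X\ \subseteq\ \{v:D_v(z,z')>\rho/2\}.
\end{equation}
If $|X|\ge2^{k+2}$, it returns at once.
\item In phase III, it undoes the change of labels outside $X$. By Lemma~\ref{lm:rigid}(a), the function $x-x'$ on $V\setminus X$ is $\delta$-Lipschitz with respect to $d'$. Let $g$ be its $\delta$-Lipschitz extension to $V$ from Fact~\ref{fact:ext}, and let $\hat z=(x'+g,d',b')$. The labels $x'+g$ agree with $x$ outside $X$. The new labels of the nodes in $X$ are written into the array.
\item In phase IV, it calls RUN$(k-1,\hat z)$, restores the labels of the nodes in $X$, and returns.
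\end{enumerate}

\begin{figure}[ht]
\centerline{\framebox{\begin{minipage}{5.6in}
\begin{tabbing}
01. \ \= {\sc If} $k=0$, {\sc Then}\\
02. \> \qquad\= Read insertions until some new edge $(u,v)$ has $x(v)-x(u)<1/4$.\\
03. \> \> {\sc If} $G$ has a cycle, report it and stop. {\sc Else Return}.\\
04. \> RUN$(k-1,z)$.\\
05. \> $z'=(x',d',b')\leftarrow\text{PROJECT}(z,G,\alpha_k)$. Find a set $X$ satisfying~\eqref{eq:X}.\\
06. \> {\sc If} $|X|\ge2^{k+2}$, {\sc Then Return}.\\
07. \> Extend $x-x'$ from $V\setminus X$ to a $\delta$-Lipschitz function $g$ on $(V,d')$.\\
08. \> Give each $v\in X$ the label $x'(v)+g(v)$.\\
09. \> RUN$(k-1,(x'+g,d',b'))$.\\
10. \> Give each $v\in X$ the label $x(v)$, and {\sc Return}.
\end{tabbing}
\end{minipage}}}
\caption{\label{fig:run}Subroutine RUN$(k,z)$, where $z=(x,d,b)$.}
\end{figure}

The following property shows that the hypotheses of Lemmas~\ref{lm:approx} and~\ref{lm:rigid} hold where we used them.

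\begin{property}\label{prop:inv}
Whenever {\rm RUN}$(k,z)$ is called, the current graph $G$ satisfies $z\in K(G,\alpha_k)$, and each load of $z$ is within $\alpha_k+1/(4L)\le3/4$ of $2$.
\end{property}

\begin{proof}
This holds for the initial call, where $G$ is empty and $\alpha_H=0$. Suppose that it holds for a call at level $k\ge1$. Since $\alpha_{k-1}=\alpha_k+1/(4L)$, it holds for the call in phase I. In phase IV, we have $z'\in K(G,\alpha_k)$, and $g$ is $\delta$-Lipschitz with $\delta\le1/(4L)$. So $\hat z\in K(G,\alpha_{k-1})$. By (P1) and Lemma~\ref{lm:perturb}(a), the loads of $\hat z$ differ from those of $z$ by at most $1/n+1/(8L)\le1/(4L)$.
\end{proof}

\subsection{Bounding the Total Recourse of Our Algorithm}\label{sec:total}

We now show that a call returns only after the inserted edges have forced a large divergence from its starting state. Note that $G$ is acyclic whenever a call returns.

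\begin{lemma}\label{lm:progress}
If {\rm RUN}$(k,z)$ returns when the current graph is $G$, then $\Delta(z,G,\alpha_k)\ge T_k$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$, suppose that $\Delta(z,G,\alpha_0)<T_0=\rho/2$. Let $y=(x',d',b')$ be a projection of $z$ onto $K(G,\alpha_0)$. It is balanced, and every share $D_v(z,y)$ is less than $\rho$. By Lemma~\ref{lm:rigid}(a), every edge $(u,v)$ of $G$ satisfies
\[
x(v)-x(u)\ \ge\ x'(v)-x'(u)-\delta\,d'(u,v)\ \ge\ (1/2-\delta)\,d'(u,v)\ \ge\ 1/4 .
\]
So the call would not have returned.

Now let $k\ge1$, and let $G_1$ be the graph at the end of phase I. Suppose first that the call returns in phase II, so that $G=G_1$. By~\eqref{eq:X}, we have $D(z,z')\ge|X|\rho/4\ge2^k\rho\ge2T_k$. Then (P2) gives $\Delta(z,G,\alpha_k)\ge2T_k-1/n\ge T_k$.

Otherwise both recursive calls have returned, the first at the graph $G_1$ and the second at $G\supseteq G_1$. Since $K(G_1,\alpha_k)\subseteq K(G_1,\alpha_{k-1})$, the induction hypothesis for the first call gives
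\[
\Delta(z,G_1,\alpha_k)\ \ge\ \Delta(z,G_1,\alpha_{k-1})\ \ge\ T_{k-1}.
\]
The induction hypothesis for the second call, and Lemma~\ref{lm:perturb}(b) applied to $z'$ and $g$, give
\[
T_{k-1}\ \le\ \Delta(\hat z,G,\alpha_{k-1})\ \le\ \Big(1+\frac1L\Big)\Delta(z',G,\alpha_k)+\frac1n .
\]
Combining these two inequalities with (P3), we obtain
\[
\Delta(z,G,\alpha_k)\ \ge\ \Delta(z,G_1,\alpha_k)+\Delta(z',G,\alpha_k)-\frac1n\ \ge\ \Big(2-\frac1L\Big)T_{k-1}-\frac2n\ \ge\ T_k .
\]
The last step uses $T_{k-1}/L\ge\rho/(2L)\ge2/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:total}]
Recall that $\alpha_H=0$ and $T_H>C_0nL^2$. By Lemmas~\ref{lm:initial} and~\ref{lm:progress}, the call RUN$(H,z_0)$ never returns. So after every insertion that leaves $G$ acyclic, control reaches a call at level $0$ that waits for the next insertion. By Property~\ref{prop:inv}, the edges present when that call began satisfy $x(v)-x(u)\ge1/2$. The edges it has accepted since then satisfy $x(v)-x(u)\ge1/4$. Hence the labels are valid, and an edge that closes a cycle is always detected. The labels belong to a state, so they differ by at most $2n$.

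There are at most $2^{H-k}$ calls at level $k$. Apart from its recursive calls, each of them writes at most $2\cdot2^{k+2}$ labels if $k\ge1$, and none if $k=0$. By~\eqref{eq:H}, the total number of label changes is at most
\[
\sum_{k=1}^H2^{H-k}\cdot2^{k+3}=8H\cdot2^H=O(nL^{11}).
\]

Finally, there are $O(nL^{10})$ calls in all. Each output of PROJECT has $n^{O(1)}$ bits, and phase III adds $n^{O(1)}$ bits to the labels at each level of the recursion. So the total running time is polynomial.
\end{proof}

\subsection{Bounding the Recourse of Every Node}\label{sec:node}

To prove Theorem~\ref{th:main}, we test for a cycle directly after each insertion, and run the algorithm of Theorem~\ref{th:total} on an auxiliary graph with $2n$ nodes. Let $x$ be the labels it maintains. Let $M=O(n\log^{11}n)$ be the above bound on its number of label changes, and put $T=\lceil4M/n\rceil$.

Each $v\in V$ owns a set $S(v)$ of auxiliary nodes, called its \emph{copies}. Initially each node has one copy, and the other $n$ auxiliary nodes are \emph{spare}. For each edge $(u,v)$ of $G$, the auxiliary graph has an edge from every copy of $u$ to every copy of $v$. It has no other edges, so it is acyclic whenever $G$ is.

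We keep a value $\ell(v)$ for each $v\in V$, initially the label of its copy, and maintain the invariant
\begin{equation}\label{eq:hull}
\min_{a\in S(v)}x(a)\ \le\ \ell(v)\ \le\ \max_{a\in S(v)}x(a).
\end{equation}
After an insertion into $G$, we insert the corresponding auxiliary edges. Then, while some node $v$ violates~\eqref{eq:hull}, we \emph{reset} $\ell(v)$ to a median of the labels of its copies. Right after every $T$-th reset of $v$, we \emph{double} $S(v)$: we add $|S(v)|$ spare nodes to it and insert their edges.

\begin{lemma}\label{lm:copies}
The spare nodes never run out, and each node is reset $O(T\log n)$ times.
\end{lemma}

\begin{proof}
Consider a reset of $v$ at which $|S(v)|=s$. At the previous reset of $v$, or at the start if there was none, $v$ had $s'\ge s/2$ copies. At that moment at least $s'/2$ of them had labels at most $\ell(v)$, and at least $s'/2$ had labels at least $\ell(v)$. Since~\eqref{eq:hull} now fails, all the copies in one of these two groups have changed their labels. We charge the reset to these changes, of which there are at least $s/4$. No change is charged twice.

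A doubling that asks for $s$ spare nodes follows $T$ resets at size $s$, so it accounts for at least $Ts/4$ label changes. Hence, up to and including any request, the total number of spare nodes requested is at most $4M/T\le n$. In particular $|S(v)|\le n+1$, so $v$ is doubled at most $\log_2(n+1)$ times. It is therefore reset fewer than $T(1+\log_2(n+1))$ times.
\end{proof}

By Lemma~\ref{lm:copies}, the loop that restores~\eqref{eq:hull} terminates, and the total time is polynomial. When~\eqref{eq:hull} holds, every edge $(u,v)$ of $G$ satisfies
\[
\ell(v)-\ell(u)\ \ge\ \min_{a\in S(v)}x(a)-\max_{a\in S(u)}x(a)\ \ge\ 1/4,
\]
and any two values of $\ell$ differ by at most $4n$. Fix a node $v_0$, and define the priorities
\[
\pi(v)=\big\lfloor4\,(\ell(v)-\ell(v_0))\big\rfloor .
\]
These are integers in $[-16n,16n]$ that increase strictly along every edge. The priority of $v$ changes only when $v$ or $v_0$ is reset, which happens $O(T\log n)=O(\log^{12}n)$ times. This proves Theorem~\ref{th:main}.\qed

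\appendix

\section{Computing the Projections: Proof of Lemma~\ref{lm:approx}}\label{app:precision}

Fix a node $v_0$. Let $Q$ be the polytope of states with $x(v_0)=0$ and $|b(r,v)|\le2L$ for all $r,v$. By Lemma~\ref{lm:bounds}, every balanced state lies in $Q$ after a constant is added to its labels. We normalize all balanced states in this way, including $z$ and its projection $z^\circ$ onto $K(G,\alpha)$.

On $Q$, all weights are at most $n^{O(1)}$. Their logarithms are linear functions with bounded coefficients and with absolute value $O(n)$. So the loads are $n^{O(1)}$-Lipschitz on $Q$, and $D$ is $n^{O(1)}$-Lipschitz on $Q\times Q$, in the Euclidean norm.

The function $D(z,\cdot)$ is also $n^{-O(1)}$-strongly convex on $Q$. Indeed, its Hessian at $y$ is the sum over all triples of $P_y\cdot(\nabla\ln P_y)(\nabla\ln P_y)^{\top}$. The triples $(r,v,v)$ and $(2^L,u,v)$ have weight at least $n^{-O(1)}$ throughout $Q$. The logarithms of their weights determine the state by linear formulas with polynomially bounded coefficients. The triples $(r,v,v)$ give $b$. Adding and subtracting the logarithms for $(2^L,u,v)$ and $(2^L,v,u)$ then gives $d(u,v)$ and $x(v)-x(u)$.

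Up to an additive constant, $D(z,y)=\sum(P_y-P_z\ln P_y)$. We minimize this convex function over the rational polytope $Q\cap K(G,\alpha)$, which has $O(n^3)$ defining inequalities. For any constant $\gamma$, the ellipsoid method~\cite{GLS}, run in the affine hull of the polytope, finds in polynomial time a feasible point $z'$ whose value is within $n^{-\gamma}$ of the minimum. For this accuracy the weights $P_z$ are needed only to $O(\log n)$ bits. So the size of $z'$ is bounded by a fixed polynomial in $n$, whatever the size of $z$.

By strong convexity, $\|z'-z^\circ\|\le n^{-\gamma/2+O(1)}$. For large enough $\gamma$ this gives (P2). It also gives (P1), because $z^\circ$ has the same loads as $z$. In particular, $z'$ is balanced. For (P3), let $y\in Q$ be a projection of $z^\circ$ onto $K(G',\alpha)$. Then
\[
\Delta(z',G',\alpha)\ \le\ D(z',y)\ \le\ D(z^\circ,y)+1/n\ =\ \Delta(z^\circ,G',\alpha)+1/n,
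\]
and (P3) follows from Lemma~\ref{lm:proj}.\qed

\section{Strong Components and 2-SAT: Proof of Corollary~\ref{cor:main}}\label{app:cor}

\noindent{\bf Strong components.}
After each insertion we recompute the strongly connected components. Each component has a representative, and when several components merge, the representative of a largest one is kept. Let $\sigma(v)$ be the representative of the component of $v$. It changes at most $\log_2n$ times, since the component of $v$ at least doubles in size each time.

We run the algorithm of Theorem~\ref{th:main} on an auxiliary graph with node-set $V$. After each insertion into $G$, we consider every edge $(u,v)$ of $G$ with $\sigma(u)\ne\sigma(v)$, and insert the auxiliary edge $(\sigma(u),\sigma(v))$ if it is not already present. Every auxiliary edge corresponds to a path in $G$. So an auxiliary edge that closed a cycle would join two nodes of the same component, and we never insert such an edge. Hence the auxiliary graph stays acyclic.

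Give each node $v$ the key $(\pi(\sigma(v)),\sigma(v))$, and compare keys lexicographically. Two nodes have the same key exactly when they lie in the same component, and keys increase along the edges between components. A node has $O(\log n)$ representatives over time, and the priority of each of them changes $O(\log^{12}n)$ times. So each key changes $O(\log^{13}n)$ times.

\medskip\noindent{\bf 2-SAT.}
We use the implication graph of Aspvall, Plass and Tarjan~\cite{APT}. Its nodes are the $2n$ literals, and a clause $a\vee b$ contributes the edges $(\bar a,b)$ and $(\bar b,a)$. We maintain the keys above on this graph. If a literal and its negation lie in the same component, then the formula is unsatisfiable. Otherwise we make a literal true when its key is larger than that of its negation. If both literals of a clause $a\vee b$ were false, we would have
\[
\mathrm{key}(a)<\mathrm{key}(\bar a)\le\mathrm{key}(b)<\mathrm{key}(\bar b)\le\mathrm{key}(a),
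\]
which is impossible. So the assignment satisfies the formula. A variable is flipped only when the key of one of its two literals changes, and hence $O(\log^{13}n)$ times.\qed

\end{document}
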